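# Breathers and the failure of soliton resolution on an open set of data for a three-dimensional NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ we construct a $C^k$ focusing nonlinearity, cubic at small amplitude and saturated at large amplitude, for which the Schrödinger equation on $\mathbb R^3$ has an exponentially localized breather. For a nonempty open set of data in $H^1\cap L^1$, with no symmetry assumption, the solution converges to this breather plus a free wave. For this equation soliton resolution therefore fails, even for generic localized data and even along sequences of times.

## 1. Introduction

Consider
$$iu_t+\Delta u+\mathcal N(u)=0,\qquad \mathcal N(u)=f(|u|^2)u,\qquad x\in\mathbb R^3.\tag{1}$$
The soliton resolution conjecture asserts that generic bounded solutions split into receding solitary waves and a free wave. Tao [1] formulates it for the cubic equation and its versions saturated at large amplitude, allowing breathers only for "a small unstable set of data". He ends by asking whether breathers exist at all in higher dimensions.

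**Previous results.** In the radial three-dimensional case, Tao [1] and Liu–Soffer [3] split bounded solutions into radiation and a weakly localized part. In dimensions $d\ge5$, Tao [2] proved that the nonradiative part has a (concentration-)compact attractor. Soliton resolution then amounts to saying that the attractor consists of solitons. In [2], breathers are expected to be very unstable if they exist.

Breathers are known for the integrable cubic equation on the line [4]. They are also known for the logarithmic equation, which has no free radiation. Multifrequency waves exist for Klein–Gordon equations with a mean-field interaction that breaks translation invariance [5]. There are nonexistence theorems under virial or compact-spectrum hypotheses [6, 7].

For the energy-critical wave equation, Chen, Holmer and Shen [8] recently disproved resolution with fixed profiles. Their solution drifts along a family of stationary states, so it still resolves along subsequences.

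I know of no earlier finite-energy breather for (1) with $f\in C^1([0,\infty))$ in dimension above one, and of no earlier open set of data on which resolution fails.

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $\mathbf g=(\alpha,b,v)$ put $(\mathbf gu)(x)=e^{i\alpha+iv\cdot(x-b)}u(x-b)$.

**Theorem.** For every integer $k\geq1$ there is $f\in C^k([0,\infty))$, with $f>0$ on $(0,\infty)$, $f(s)=s$ for small $s$, and $f(s)=1$ for large $s$, such that the following hold.

**(a)** Equation (1) has an $H^1$ solution $e^{i\omega_0t}U(\Omega_*t,x)$ with $\omega_0,\Omega_*>0$. Here $U:\mathbb T\times\mathbb R^3\to\mathbb C$ is radial and exponentially decaying in $x$, and $\|U(\theta)\|_\infty$ is not constant.

**(b)** There is a nonempty open set $\mathcal O\subset H^1\cap L^1(\mathbb R^3)$ such that every solution with $u(0)\in\mathcal O$ satisfies
$$u(t)=\mathbf g(t)U(\theta(t))+e^{it\Delta}u_++o_{L^2}(1)\qquad(t\to\infty),$$
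where $u_+\in H^1$, $\dot\theta\to\Omega_*$, and $v(t)$ converges.

**(c)** For such a solution there is no sequence $t_n\to\infty$ along which
$$u(t_n)=e^{it_n\Delta}\tilde u+\sum_{j=1}^Je^{i\alpha_{jn}}R_j(\cdot-b_{jn})+o_{L^2}(1),$$
where $\tilde u\in L^2$, the $R_j$ are profiles of standing or travelling solitary waves, and $|b_{jn}-b_{j'n}|\to\infty$ for $j\ne j'$.

Since $f$ is bounded, every $H^1$ solution is global and bounded in $H^1$. The set $\mathcal O$ contains a nonempty open subset of Schwartz space. The nonlinearity is specially constructed, so the theorem does not decide the conjecture for pure powers or for generic $f$. I also do not claim openness in $H^1$ alone.

**Method.** A soliton with an internal mode normally radiates through the harmonics $n\ge2$ of that mode. This is the Fermi golden rule [9, 10]. We cancel finitely many harmonics by changing $f$ at tiny amplitudes (§3). We cancel all the others by changing $f$ near the peak amplitude, which leads to a perturbed Abel equation (§§4–5). Near the resulting breather, we arrange that the averaged radiation damping is $\dot y_n=-c_ny_n^2$, $n=2,3$. An open sector is then attracted to the breather (§6).

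Throughout, $r=|x|$ and $\langle u,v\rangle=\operatorname{Re}\int u\bar v$. The spaces $L^2_\nu,H^1_\nu$ carry the weight $e^{\nu r}$. We expand periodic functions as $F=\sum F_ne^{-in\theta}$, and call $F$ *reversible* if all $F_n$ are real.

## 2. A soliton with one internal mode

Let $Q=Q_\omega$ be a positive radial solution of $(\Delta-\omega)Q+\mathcal N(Q)=0$. Put $L=-\Delta+\omega-f(Q^2)$ and $W=f'(Q^2)Q^2$. The linearized equation at frequency $\lambda$ is
$$A(\lambda)(p,q):=\big((L-\lambda)p-W(p+q),\ (L+\lambda)q-W(p+q)\big)=0.$$
For $\operatorname{Im}\lambda\ge0$, a solution is *outgoing* if it solves the corresponding integral equation with the free resolvent at $\lambda+i0$. This includes eigenfunctions and threshold resonances.

Call $(f,\omega_0)$ *admissible* if $f$ is smooth, $f(0)=0$, $f=1$ on $[2,\infty)$, $0<\omega_0<1$, and the following hold at $\omega_0$.

* $Q$ has its unique maximum at $0$, and $Q(0)^2>2$. The operator $L-2W$ is invertible on radial functions, and $\partial_\omega\|Q\|_2^2\ne0$.
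* Nonzero outgoing solutions exist only for $\lambda=0,\Omega,-\Omega$. These eigenvalues have algebraic multiplicities $8,1,1$.
* $3/4<\Omega/\omega<1$ and $\partial_\omega(\Omega/\omega)\ne0$. The eigenvector $\xi=(\xi_1,\xi_2)$ at $\Omega$ is real and radial, with $(\xi_1+\xi_2)(0)<0$.

Since $L\geq0$, we can normalize $\|\xi_1\|_2^2-\|\xi_2\|_2^2=1$. Put $\kappa=\sqrt{\omega-\Omega}<\sqrt\omega/2$.

Admissibility persists when $Q$, the potentials and their $\omega$-derivatives change little in $\langle x\rangle^{-10}L^\infty$. Away from the eigenvalues this follows from the weighted bounds for the free resolvent. Near them it follows from eigenvalue perturbation theory, since the symmetries supply eight generalized eigenvectors at $0$.

**Lemma 1.** There is an admissible pair with $f\ge0$, with $f=0$ near $0$, and with $\xi_1$ a nonzero multiple of $e^{-\kappa r}/r$ for large $r$.

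*Proof.* **The step model.** Start with $f=\mathbf 1_{s>1}$. For $\beta\in(\pi/2,2]$ put $\omega=\cos^2\beta$ and $R=\beta/\sin\beta<2.2$. The soliton is a multiple of $\sin(\beta r/R)/r$ for $r<R$ and of $e^{-\sqrt\omega r}/r$ for $r>R$, with $Q(R)=1$ and $Q(0)=R$.

Rescale the interface to $r=1$ and put $m=-\beta\cot\beta<1$. Then
$$L=-\Delta+m^2-R^2\mathbf 1_{r<1},\qquad 2W=c_*\delta_{r=1},\qquad c_*=\frac{\beta^2+m^2}{1+m}\le\pi.$$
The last inequality follows from $m\ge\beta(\beta-\pi/2)$.

In angular momentum $\ell$, let $J_\ell$ be the Jost function of $L$, and let $G_\ell(\lambda)$ be its Green function at $r=r'=1$. Outgoing solutions correspond to zeros of the matching determinant
$$J_\ell(\lambda)J_\ell(-\lambda)(1-h_\ell(\lambda)),\qquad h_\ell=\tfrac{c_*}2\big(G_\ell(\lambda)+G_\ell(-\lambda)\big).\tag{2}$$
Since $R<\pi$, the only Jost zero is the simple zero of $J_0$ at $0$. By the spectral theorem,
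$$h_\ell=c_*\int_{m^2}^\infty\frac{E\,d\mu_\ell(E)}{E^2-\lambda^2}.$$
Hence, off the continuous spectrum, $h_\ell=1$ forces $\lambda^2$ to be real. On $\lambda^2\le m^4$ the function $h_\ell$ is strictly increasing in $\lambda^2$.

For $\ell=1$, translation invariance gives $h_1(0)=1$, which is a double zero of (2).

For $\ell\ge2$ we have $\int|\nabla u|^2\ge5\int_{r=1}|u|^2$ and $\int|\nabla u|^2\ge20\int_{r<1}|u|^2$. The second inequality holds because the first zero of the spherical Bessel function $j_1$ exceeds $4.49$. Thus $G_\ell(\lambda)\le1/3.7$ for $\lambda\le m^2$, and $h_\ell<1$ for $\lambda^2\le m^4$.

For $\lambda>m^2$, $G_\ell(\lambda+i0)$ is real only if it vanishes, and then $h_\ell=\frac{c_*}2G_\ell(-\lambda)$. For $\ell\ge1$ this is at most $\frac{c_*}2G_1(0)=\frac12$. For $\ell=0$ use
$$G_0(\lambda)^{-1}=\sqrt{\beta^2+\lambda}\,\cot\sqrt{\beta^2+\lambda}+\sqrt{m^2-\lambda}.\tag{3}$$
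Vanishing of $G_0$ requires $\lambda\ge\pi^2-\beta^2>4$. Then $G_0(-\lambda)<1/2$, so $h_0<1$. There are therefore no embedded zeros.

Put $H(\beta,\vartheta)=h_0(\vartheta m^2)$. As $\beta\downarrow\pi/2$, formula (3) gives
$$2mH/c_*\to(\sqrt{1+\vartheta}-\sqrt{1-\vartheta})/\vartheta$$
uniformly on $|\vartheta|=1/2$, and hence at $\vartheta=0$. So $H(\beta,0)\to\infty$. At $\beta=2$, formula (3) gives $G_0(m^2)<-0.6$ and $G_0(-m^2)<1.1$, so $H(2,1)<1$.

Let $\beta_0$ be the last root of $H(\beta,0)=1$, and let $\beta_1$ be the next root of $H(\beta,0.9)=1$. On $(\beta_0,\beta_1)$ there is exactly one root $\vartheta(\beta)=\Omega/\omega$. It is simple and analytic in $\beta$, and it runs from $0$ to $0.9$.

Normalize $a=\xi_1+\xi_2$ temporarily by $a(1)=1$. As $\beta\downarrow\beta_0$, $a$ tends to $c_*L^{-1}P_{Q^\perp}\delta_{r=1}$. The operator $L-2W$ maps this limit to a nonzero multiple of $Q$. It is injective on radial functions, because pairing a kernel element with $Q$ shows that the element vanishes at $r=1$. The limit is therefore a nonzero multiple of $\partial_\omega Q$, and $\partial_\omega Q(0)=dR/d\omega\ne0$.

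So none of the analytic functions $a(0)$, $\vartheta'$, $\partial_\omega\|Q\|_2^2$ vanishes identically. (The mass diverges as $\beta\downarrow\pi/2$.) Choose $\beta$ with $\vartheta>3/4$ at which all three are nonzero. Also $\xi_1(1)\neq0$, because $G_0(\Omega)\ne0$.

**Smoothing.** Smooth the step monotonically in $|s-1|\le\delta$, and shoot from the value $Q(0)$. In the step model, the matching function $(rQ)'/(rQ)+\sqrt\omega$ at the interface has nonzero derivative in $Q(0)$. Inside the layer use $Q$ as the independent variable. The transit map for $r$, $Q'$ and the accumulated mass then tends to the identity in $C^1$, including in $\omega$.

Hence there is a nondegenerate branch of solitons whose mass converges in $C^1$. Moreover $f(Q^2)$ converges in $L^1(dr)$, and $W\ge0$ converges weakly to the shell measure. So the determinants (2) and the regular solutions converge locally uniformly.

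Only bounded $\ell$ and $\lambda$ need to be considered. Indeed, the free half-line Green kernel is
$$\frac2\pi\int_0^\infty\frac{\hat\jmath_\ell(\rho r)\hat\jmath_\ell(\rho r')}{\rho^2-E}\,d\rho,\qquad \hat\jmath_\ell(x)=xj_\ell(x).$$
Landau's bound $\sup_{\mu\geq0}|J_\mu(x)|\le x^{-1/3}$ for Bessel functions [11] gives $|\hat\jmath_\ell|+|\hat\jmath_\ell'|\lesssim\langle x\rangle^{1/6}$. So the kernel tends to zero as $\ell+|E|\to\infty$, uniformly for bounded $r,r'$. A Neumann series then excludes outgoing solutions.

Hurwitz's theorem gives the required spectrum for small $\delta$. The double zeros at $0$ stay there by symmetry, and the simple zero near $\Omega$ stays real. Finally $\Omega/\omega$ remains nonconstant, so we can choose $\omega_0$ where its derivative is nonzero. ∎

**Lemma 2.** Fix an admissible pair, $0<\nu<\kappa$, and $\lambda\ge3\omega/2$. The regular radial solutions of $A(\lambda)\Psi=0$ with $r\Psi$ bounded are spanned by one real $\Psi_\lambda=(\Psi^+,\Psi^-)$. Its component $r\Psi^+$ is asymptotic to a nonzero sinusoid.

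For radial $h\in L^2_\nu$, the equation $A(\lambda)w=h$ has a solution in $H^1_\nu$ if and only if $\int h\cdot\Psi_\lambda=0$. The solution is unique, and $\|w\|_{H^1_\nu}\lesssim\|h\|_{L^2_\nu}$ uniformly in $\lambda$.

For large $\lambda$ we may normalize $\Psi^+(0)=1$, and then $|r\Psi_\lambda|\lesssim\lambda^{-1/2}$. This last statement depends on the potentials only through their $L^1(dr)$ norms.

*Proof.* Multiply by $r$ to obtain a Dirichlet system on the half-line. Its free outgoing kernel is $O(\lambda^{-1/2})$, with derivative $O(1)$. The outgoing problem is uniquely solvable with the same bounds, by the Fredholm alternative for bounded $\lambda$ and by a Neumann series for large $\lambda$.

Adding an outgoing correction to $(\sin(\sqrt{\lambda-\omega}\,r),0)$ gives $r\Psi$ and its asymptotics. A bounded solution is determined by its incoming amplitude, so $\Psi$ is unique up to a scalar and can be taken real.

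By Green's formula, the outgoing amplitude of $w$ is a nonzero multiple of $\int h\cdot\Psi$. When it vanishes, represent the first component by integration from infinity and the second by its decaying kernel. This gives the weighted bound. ∎

## 3. Prescribing finitely many radiation coefficients

We use a refined profile in the sense of Cuccagna–Maeda [12]. Fix $K$, and fix real radial $\psi_n\in C_c^\infty$ with $\int\psi_n\Psi^+_{n\Omega}\ne0$ for $2\le n\le K$. There are polynomials with real coefficients
$$\Phi=\sum_{a+b\le K}\Phi_{ab}\zeta^a\bar\zeta^b=Q+\zeta\xi_1+\bar\zeta\xi_2+\cdots,\qquad \Lambda=\Omega+\sum_{3\le 2j+1\le K}\Lambda_j|\zeta|^{2j}$$
such that
$$(\Delta-\omega)\Phi+\mathcal N(\Phi)+\Lambda(\zeta\partial_\zeta-\bar\zeta\partial_{\bar\zeta})\Phi=\sum_{\substack{a-b\ge2\\ a+b\le K}}\gamma_{ab}\zeta^a\bar\zeta^b\psi_{a-b}+O(|\zeta|^{K+1}).\tag{4}$$

To construct them, induct on the degree $a+b$. With $n=a-b\geq0$, the equation prescribes $A(n\Omega)(\Phi_{ab},\Phi_{ba})$ in terms of lower degrees.

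* For $n=0$, invert $L-2W$.
* For $n=1$, solvability determines $\Lambda_b$, and we take the solution orthogonal to $\xi$.
* For $n\ge2$, Lemma 2 determines $\gamma_{ab}$.

The coefficients depend smoothly on $\omega$ and on finite-dimensional variations of $f$. They lie, with all derivatives, in $L^2_\nu$ for every $\nu<\kappa$.

**Proposition 3.** There are an admissible pair $(f_0,\omega_0)$ and functions $h_i\in C_c^\infty((0,2))$ with the following properties. The function $f_0$ is positive on $(0,\infty)$ and equals $\delta_0s$ near $0$. For $f_{\mathbf t}=f_0+\sum t_ih_i$, the map
$$\mathbf t\mapsto(\gamma_{ab},\partial_\omega\gamma_{ab})_{a,b}\big|_{\omega_0}$$
vanishes at $0$ and has surjective differential there. The soliton and the potentials can be taken arbitrarily close to those of Lemma 1.

*Proof.* Call such a zero regular. We induct on $J=2,\dots,K$, starting from Lemma 1. Suppose that $f$ vanishes near $0$ and gives a regular zero, at $\mathbf t=0$, for all degrees below $J$.

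For large $R$ put
$$E=e^{(\sqrt{\omega_0}-\kappa)R},\qquad \tau=e^{\sqrt{\omega_0}R}E^{-J},\qquad f^\sharp(s)=f_{\mathbf t}(s)+\tau h\big(s/Q_{\omega_0}(R)^2\big).$$
Here $h$ ranges over a bounded subset of a finite-dimensional subspace of $C_c^\infty((0,\infty))$. Since $\kappa<\sqrt{\omega_0}/2$, the number $\tau$ is exponentially small. Restrict to $|\mathbf t|+|\omega-\omega_0|\le R^{-2}$. Write $X\prec Y$ if $|X|\le C_\nu e^{\nu R}Y$ for every small $\nu>0$, with functions measured in $H^1_\nu$.

We claim that each coefficient of degree $j\le J$ changes by an amount $\prec E^{j-J}$. The new nonlinear term is supported at $r=R+O(1)$, where $\tau Q\prec E^{-J}$, and its linearization is $O(\tau)$. Contraction and perturbation of a simple eigenvalue therefore give the claim for $j=0,1$.

At degree $j\ge2$, the new forcing is $\tau Q^\sharp$ times a polynomial in $w_{ab}=\Phi^\sharp_{ab}/Q^\sharp$. This polynomial has bounded coefficients and weighted degree $j$. On $r=R+O(1)$, the induction hypothesis and the decay of the old coefficients give
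$$w_{10}-\xi_1/Q\prec\tau E,\qquad w_{01}\prec1+\tau E,\qquad w_{ab}\prec E+\tau E^{a+b}\quad(a+b\ge2).$$
Since $|\xi_1/Q|\approx E$, the monomial $w_{10}^j$ has size $E^j$, and all other monomials are smaller by an exponential factor. Every other change in the equation is either $\prec E^{j-1-J}$ or an exponentially small multiple of the unknown. The solvers used for (4) now prove the claim.

Differentiating the equations in $\omega$, $\mathbf t$ or $h$ only introduces factors $\prec1$. So the same bounds hold for these derivatives.

Thus at degree $J$, up to exponentially small errors, the change of $\gamma_{ab}$ comes from the coefficient of $\zeta^a\bar\zeta^b$ in
$$\tau Q\,h(X|1+w|^2)(1+w),\qquad X=Q^2/Q_{\omega_0}(R)^2,\quad w=\zeta\xi_1/Q.$$
With $D=X\partial_X$, this coefficient is $\tau Q(\xi_1/Q)^J\binom{D+1}{a}\binom Dbh(X)$.

Define $R_\omega$ by $Q_\omega(R_\omega)=Q_{\omega_0}(R)$. Put $n=a-b$ and
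$$z_n=J(\sqrt\omega-\kappa)-\sqrt\omega+i\sqrt{n\Omega-\omega}.$$
For large $r$, the functions $rQ$ and $r\xi_1$ are exact exponentials and $r\Psi^+_{n\Omega}$ is an exact sinusoid. Pairing with $\Psi_{n\Omega}$ and integrating by parts gives
$$\gamma^\sharp_{ab}-\gamma_{ab}=\tau\operatorname{Im}\big[e^{z_nR_\omega}\big(C_{ab}\hat h_n+O(1/R)\big)\big],\qquad \hat h_n=\int h(e^{-2\sqrt\omega\rho})e^{z_n\rho}\,d\rho .$$
The error has the same bound after differentiation in $\omega$ and $h$. We have $C_{ab}\neq0$, because the binomial polynomials have only real roots.

Now $R^{-1}\partial_\omega(z_nR_\omega)\to\sqrt\omega\,\partial_\omega(z_n/\sqrt\omega)$. This limit is not real, since $\partial_\omega(\Omega/\omega)\ne0$. Let $R\to\infty$ along a sequence on which the phases converge. The changes in $(\gamma_{ab},R^{-1}\partial_\omega\gamma_{ab})_{a+b=J}$ then converge in $C^1$ to an invertible real-linear function of $(\hat h_n)_n$.

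Nonnegative $h$ realize every vector $(\hat h_n)_n$. Otherwise, separating the convex cone of realized vectors would give a nonzero nonnegative trigonometric sum of mean zero. So we can choose finitely many $h\ge0$ whose images positively span.

First solve the lower-degree equations for $\mathbf t$, which is exponentially small together with its $h$-derivative. Then solve the equations of degree $J$ by the inverse function theorem. We obtain a regular zero at which all added bumps have positive coefficients. The bounds in degrees $0$ and $1$ preserve admissibility and the nonzero tail of $\xi_1$. This completes the induction.

Finally add $\delta_0s\chi(s)$, where $\chi\ge0$ equals $1$ on $[0,3/2]$ and is supported in $[0,2)$. The regular zero persists for small $\delta_0>0$. ∎

Changing the $\psi_n$ multiplies the vector $(\gamma_{ab})$ by a smooth invertible matrix that is triangular in the degree. Indeed, by induction, the changes in $\Phi$ and $\Lambda$ lie in the ideal generated by the $\gamma_{ab}$. So regularity of the zero is unaffected, and we may assume that, for $f_0$,
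$$\psi_2,\psi_3\perp Q,\ \partial_\omega Q,\ \xi_1,\ \xi_2.\tag{5}$$

## 4. Prescribing all high harmonics

Notation in this section is local. Fix an even integer $M\ge100$. Put $c=1-\cos\theta$, $S(x)=\sin\sqrt x/\sqrt x$, and $z=|y|^2$ for $y\in\mathbb R^3$. On the product of $\mathbb T$ with a ball, use the algebra
$$\mathfrak B=H^{M-7}_{\theta,y}\cap H^{M-1/2}_\theta L^2_y\subset C^{M-10}.$$
Let $\sigma$ and $B$ be radial and reversible on $|y|<2$, with $\sigma$ real and
$$\sigma(0,0)=0,\qquad\sigma(\pi,0)=2,\qquad\|\sigma-(c-z)\|_{\mathfrak B}+\|B-1\|_{\mathfrak B}\lesssim\varepsilon.\tag{6}$$
Let $\kappa_n^2=\varepsilon(a_1n+a_2)$, with $a_1,a_2$ in a compact subset of $(0,\infty)$. Let $\mathcal G$ act on the $n$th harmonic as the inverse of $-\Delta-\kappa_n^2$. Its kernel is $\cos(\kappa_n|y|)/4\pi|y|$ if $\kappa_n^2\geq0$, and $e^{-|\kappa_n||y|}/4\pi|y|$ otherwise.

**Proposition 4.** For small $\varepsilon$ there is a linear map $D\mapsto g$ with the following properties. It takes real sequences with $\|D\|=\|n^{3M}D_n\|_{\ell^2(n\ge2M)}<\infty$ to real functions on $(-\infty,2]$ that vanish on $(-\infty,0]$. The function $F=g(\sigma)B$ is supported in $|y|^2\le3$, and
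$$\int F_nS(\kappa_n^2z)\,dy=D_n\quad(n\ge2M),$$
$$\|g\|_{C^{M/2-4}}\le C_M\|D\|,\qquad\|\mathcal GF\|_{\mathfrak B(|y|\lesssim\varepsilon^{-1/2})}\lesssim\varepsilon^{-C_M}\|D\|,$$
where $C_M$ depends only on $M$. If $(\sigma,B,a_1,a_2,D)$ converge weakly, then $g$ converges in $C^1$.

*Proof.* **Step 1: the ansatz.** For real even $\phi$, let $\Pi\phi$ be $\phi$ minus the polynomial in $c$ of degree below $M/2$ that has the same jet of order $M-2$ at $\theta=0$. The projection $\Pi$ is bounded on $H^m$ for $m\ge M-1$. For $\phi=\Pi\phi$ define
$$G(c(\theta))=c^M\phi(\theta),\qquad G=0\text{ on }(-\infty,0],\qquad g(x)=\int_{\mathbb R}G''(x-u^2)\,du.$$
Polar coordinates in $\mathbb R^4$ give the Abel identity $\int g(x-|y|^2)\,dy=\pi^2G(x)$.

Let $m\in\{M-1,M\}$ and $\|\phi\|_{H^m}=1$. By density we may take $\phi$ smooth. Put $\varpi_j(x)=x^{j-M-m/2}(2-x)^{(j-m/2)_+}$. Taylor's formula and Hardy's inequality at $\theta=0$ and $\theta=\pi$ give
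$$\begin{aligned}\|\varpi_j(c)G^{(j)}(c)\|_{L^2_\theta}&\lesssim1&&(-2\le j\le m),\\ |G^{(j)}(x)|&\lesssim x^{M+\frac m2-j-\frac14}\big(1+(2-x)^{\frac m2-j-\frac14}\big)&&(j<m).\end{aligned}\tag{7}$$
Negative orders denote primitives vanishing at $0$. The derivative $g^{(j)}$ obeys the pointwise bound stated for $G^{(j+2)}$. In particular $\|g\|_{C^{M/2-4}}\lesssim1$.

Regard $\sigma$ as a function of $(\theta,z)$. For $a\in[0,1]$ put $\Sigma(\theta,Z)=\sigma(\theta,aZ)-(1-a)Z$. By (6) and evenness,
$$\Sigma_Z=-1+O(\varepsilon),\qquad\Sigma_\theta=(1+O(\varepsilon))\sin\theta.$$
Where $\Sigma\ge0$ we therefore have $Z\le3$, $\Sigma+Z\lesssim c$, and $2-\Sigma\approx2-c+Z$. It follows that
$$\sup_{a,Z}\|\varpi_j(c)G^{(j)}(\Sigma)\|_{L^2_\theta}\lesssim1.\tag{8}$$
To see this, change variables from $\theta$ to $\Sigma$. The resulting weight is dominated by the one in (7), except when $2j\le m$ and $2-c\le Z$. That region has $\theta$-length $O(\sqrt Z)$, and on it $|G^{(j)}|\lesssim Z^{-1/4}$.

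**Step 2: differentiation.** Put $\tilde F=c^{-M}F$ and expand $\partial_\theta^m\tilde F$. In any factor that carries more than $M-30$ derivatives of $\sigma$ or $B$, split off the model value, $c-z$ or $1$. Call the terms containing the resulting difference *rough*, and the other terms *regular*.

In a rough term, the cofactor is bounded together with one $\theta$-derivative, by (7). So rough terms are $O(\varepsilon)$ in $H^{-1/2}_\theta L^2_y$.

A regular term has the form $g^{(j)}(\sigma)A(\theta,z)$. If $i_0$ derivatives fall on $c^{-M}$, then $A$ contains at least $2j-m+i_0$ factors $\sigma_\theta$. Hence
$$|\partial_\theta^l\partial_z^qA|\lesssim\varpi_{j-l}(c)\qquad(l\le2,\ q\le4).\tag{9}$$
The difference between $A$ and its model value $A^0(\theta)$ obeys (9) with an extra factor $\varepsilon$. By (8) and (9), $G^{(j-l)}(\Sigma)\partial_z^qA$ is bounded in $H^l_\theta$ for $l\le2$, uniformly in $a$ and $Z$.

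**Step 3: testing regular terms.** Test the $n$th harmonic of a regular term against a function $J_n(z)$. We measure the result in $\ell^2$ over a dyadic block $|n|\approx N$. By polar coordinates in $(y,u)$, the result is an average over $a$, with total mass $\pi^2$, of
$$\int_0^\infty\big(G^{(j+2)}(\Sigma)A(\theta,aZ)\big)_n\,ZJ_n(aZ)\,dZ.$$
Integrate by parts using $G^{(i+1)}(\Sigma)=\Sigma_Z^{-1}\partial_ZG^{(i)}(\Sigma)$, then apply (8) and Minkowski's inequality. There are four cases.

(i) *$J=1$.* Two integrations by parts give $\pi^2G^{(j)}(\sigma(\theta,0))A^0(\theta)+O_{L^2}(\varepsilon)$. Define the odd circle diffeomorphism $\tau$ by $c(\tau(\theta))=\sigma(\theta,0)$. Then $\tau'=1+O(\varepsilon)$ and $\tau-\theta=O(\varepsilon|\sin\theta|)$, so $A^0\circ\tau-A^0=O(\varepsilon\varpi_j)$. The regular terms therefore sum to
$$\pi^2\phi^{(m)}\circ\tau+O_{L^2}(\varepsilon).$$

(ii) *$J=S(\rho^2z)-1$, with the values of $\rho$ comparable across the block.* We have $|S^{(q)}(x)|\lesssim(1+x)^{-(q+1)/2}$, so $\int_0^3\sup_n|\partial_Z^q(ZJ)|\,dZ\lesssim\rho^2+\rho^4$ for $q\le4$. Integrate by parts four times. The first two boundary terms vanish. The third is $O(\rho^2)$ times a function bounded in $H^1_\theta$. The fourth, and the integrand, involve functions bounded in $H^2_\theta$. The bound is
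$$O(\rho^2/N+\rho^4/N^2).$$

(iii) *$J=S(\rho^2z)$.* Two integrations by parts give $O(1+\rho)$.

(iv) *An extra factor.* Put $w=1-e^{i\theta}$. Replace $\tilde F$ by $(z/w)^l\tilde F$ with $l\ge1$, and suppose $|(z\partial_z)^qJ_n|\lesssim1$ for $q\le2$. Move $z^l$ into the test function and integrate by parts twice. There is no boundary term. Since $|w|\gtrsim\sqrt Z$ on the support, the bound is $\int_0^3Z^{l/2-1}dZ=O(1)$. The rough terms keep their bound from Step 2.

If $|J_n|\lesssim(1+\sqrt{\varepsilon N}|y|)^{-1}$, then $\|J_n\|_{L^2(|y|<2)}\lesssim(\varepsilon N)^{-1/2}$. In that case the rough terms contribute $O(\varepsilon^{1/2})$.

**Step 4: commuting the weight.** Put $S_n=S(\kappa_n^2z)$ and $d_n=\int F_nS_n\,dy$. Multiplication by $w$ acts on Fourier coefficients as $(\nabla X)_n=X_n-X_{n+1}$. Multiplication by $c^M$ acts as $\nabla^{2M}$, up to a constant and a shift. Apply repeatedly
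$$S_n(\nabla X)_n=\nabla(SX)_n-(\nabla S)_nX_{n+1},$$
each time writing $X=\nabla(X/w)$. Stop when either $\nabla^{2M}$ stands outside or $P=4M+1$ differences have fallen on $S$. Division by $w$ is legitimate for $y\ne0$, because $\tilde F$ then vanishes near $\theta=0$.

Let $\nabla^{-1}$ denote summation from $+\infty$. We obtain $d_n=(c^M\tilde d)_n$ for $n>M$, where, for $n\geq1$, $\tilde d_n$ equals $\int S_{n+M}\tilde F_n\,dy$ plus finitely many terms. Up to constants and shifts, these terms are
$$\int(\nabla^lS)_n(w^{-l}\tilde F)_n\,dy\quad(1\le l<P),\qquad \nabla^{-q}\!\int(\nabla^PS)_n(w^{q-P}\tilde F)_n\,dy\quad(1\le q\le2M).$$
Now $\nabla^lS=(\varepsilon z)^lJ_n$ and $\nabla^PS=n^{-q}(\varepsilon z)^{P-q}J_n$. In both cases $J_n$ satisfies the hypothesis of (iv) and the bound needed for the rough terms. Each summation costs one power of $N$. So all these additional terms are $O(\varepsilon N^{-m})$ on dyadic blocks.

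**Step 5: inversion.** Define $\mathcal C\phi$ by $(\mathcal C\phi)^{(M-1)}=\phi^{(M-1)}\circ\tau$, with $\mathcal C\phi$ and $\phi$ having the same mean. This is possible because the right side is odd. The operator $\mathcal C$ is uniformly invertible on the even functions in $H^{M-1}$ and in $H^M$.

Regard $\tilde d$ as an even function, with the same mean as $\pi^2\mathcal C\phi$. Since $\kappa_n^2\approx\varepsilon N$, Steps 3 and 4 give
$$\|(\tilde d-\pi^2\mathcal C\phi)_n\|_{\ell^2(n\approx N)}\lesssim\varepsilon^{1/2}N^{-m}\|\phi\|_{H^m}\qquad(m=M-1,M).$$
By real interpolation, the operator $\phi\mapsto\tilde d-\pi^2\mathcal C\phi$ has norm $O(\varepsilon^{1/2})$ from $\Pi H^{\bar m}$ to $H^{\bar m}$, where $\bar m=M-\frac1{10}$.

On the finite-dimensional range of $1-\Pi$ we have $\mathcal C-1=O(\varepsilon)$. So $\Pi\mathcal C^{-1}$ inverts $\Pi\mathcal C$ on $\Pi H^{\bar m}$ up to $O(\varepsilon)$. Hence $\phi\mapsto\Pi\tilde d$ is invertible on $\Pi H^{\bar m}$, and for small $\varepsilon$ the norm of the inverse depends only on $M$.

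Given $D$, extend it by zero and sum $2M$ times. This gives an even $\tilde D$ with $(c^M\tilde D)_n=D_n$ for $n\geq2M$ and $\|\tilde D\|_{H^{\bar m}}\le C_M\|D\|$. Solve $\Pi\tilde d=\Pi\tilde D$. Then $\tilde d_n=\tilde D_n$ for $n\ge M/2$, so $d_n=D_n$ for $n\ge2M$.

For continuity, take a weak limit of the bounded solutions $\phi$. The functions $g$ converge in $C^1$ by compactness. Each coefficient $\tilde d_n$ passes to the limit, because its tail sums are uniformly controlled. Uniqueness identifies the limit.

**Step 6: the bound on $\mathcal GF$.** We have $|\nabla_{\theta,y}\sigma|^2\lesssim2-\sigma$. The chain rule and (7) therefore give $\|F\|_{H^{M-7}}\lesssim\|\phi\|_{H^{M-1}}$. Since $\mathcal G$ commutes with derivatives and its kernels are bounded by $1/|y|$, this controls the $H^{M-7}$ part of the norm.

Next we show $\|F\|_{H^{m-2}_\theta L^2_y}\lesssim\|\phi\|_{H^m}$. The rough terms are immediate. For a regular term, apply Cauchy–Schwarz in $u$ and substitute $x=\Sigma$. Its squared norm is at most a constant times
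$$\int|G^{(j+2)}(x)|^2(2-x)^{(2j+2-m)_++3/2}\,dx,$$
which is bounded by (7).

Let $Y$ be a dyadic block of $\partial_\theta^mF$. Then $\|Y\|_2\lesssim N^2$. Its rough part has norm $O(N^{1/2})$, and its regular amplitudes satisfy (9). By (i)–(iii), the spatial Fourier transform of the regular part at frequency $\rho$ is $O(1)$ in $\ell^2_n$ for $\rho\lesssim\sqrt N$, and $O(\rho)$ beyond.

Split $Y$ smoothly at the frequencies $\sqrt N$ and $N^{4/5}$. On the upper two pieces, the multiplier of $\mathcal G$ is $O(\rho^{-2})$. Their contribution to $\|\mathcal GY\|_2$ is therefore
$$\lesssim\Big(\int_0^{N^{4/5}}\rho^{-4}\rho^2\rho^2\,d\rho\Big)^{1/2}+N^{-8/5}N^2\lesssim N^{2/5}.$$
The low piece has $L^2$ norm $O(N^{3/4})$. The same holds with the weight $\langle y\rangle^2$, because $Y$ is compactly supported. The half-line kernel of $\mathcal G$ is bounded by $\min(r',|\kappa_n|^{-1})$. So the low piece contributes $O(\varepsilon^{-C}N^{1/4})$ on the ball in question.

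Interpolating between the two values of $m$, we see that $\phi\in H^{\bar m}$ gives $\mathcal GF\in H^{\bar m-2/5}_\theta L^2_y=H_\theta^{M-1/2}L^2_y$, with the stated bound. ∎

## 5. The breather

Choose $M$ with $M/2-4\ge k$. We will then choose $K_0$, then $K$, then $f_0$ from Proposition 3, and finally $\varepsilon$. From now on $Q,\xi,\Omega,A$ refer to $(f_0,\omega_0)$, and $\nu$ is fixed and small. Fix $r_0>0$, independent of $K$, such that $Q^2>2$ on $r\le r_0$.

**Choice of the low coefficients.** Let $\mathsf M=\frac12\int|u|^2$. Let $\mathsf E$ be the energy, so that $\mathsf E'(u)=-\Delta u-\mathcal N(u)$. Put $\mathsf J=(\mathsf E+\omega_0\mathsf M)/\Omega$.

For $f_0$ and $\zeta=\sqrt Ie^{-i\theta}$, the $\theta$-means of $\mathsf M(\Phi)$ and $\mathsf J(\Phi)$ are smooth in $(\omega,I)$. At $(\omega_0,0)$ they satisfy $\partial_\omega\mathsf M\ne0$, $\partial_\omega\mathsf J=0$ and $\partial_I\mathsf J=\frac12$. Their differential can therefore be written as
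$$\ell_2\cdot(1,2)+\ell_3\cdot(1,3),$$
where $\ell_n=\ell_n'\,d\omega+\ell_n''\,dI$ are independent linear forms. Put $\ell_n=0$ for $n>3$.

Let $e=(e_1,\dots,e_{K_0-1})$ with $|e|\le\varepsilon^K$. By Proposition 3 we can choose $\mathbf t=O(\varepsilon)$, continuously in $e$, so that at $\omega_0$
$$\gamma_{n0}=\varepsilon^{-n}(e_n-\varepsilon^6\ell_n''),\qquad\partial_\omega\gamma_{n0}=\varepsilon^{4-n}\ell_n',\qquad\gamma_{n+1,1}=\varepsilon^{4-n}\ell_n''\tag{10}$$
for $2\le n<K_0$, while all other entries vanish. Put
$$\Phi^\circ=\Phi_{\mathbf t}(\omega_0,\varepsilon e^{-i\theta}),\qquad\Omega_*=\Lambda_{\mathbf t}(\omega_0,\varepsilon^2)+e_1/\varepsilon,$$
where the second argument of $\Lambda$ is $I$. Also put
$$\boldsymbol\psi_1=\xi_1e^{-i\theta}-\xi_2e^{i\theta},\qquad\boldsymbol\psi_n=\psi_ne^{-in\theta}\quad(n\geq2).$$
By (4),
$$(i\Omega_*\partial_\theta+\Delta-\omega_0)\Phi^\circ+\mathcal N_{\mathbf t}(\Phi^\circ)=\sum e_n\boldsymbol\psi_n+\Xi^\circ,$$
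where $\Xi^\circ=O(\varepsilon^{K+1})$ in $L^2_\nu$ together with all its derivatives.

**The fixed-point map.** We seek $U=\Phi^\circ+w+w^{\rm in}$, with $w$ and $w^{\rm in}$ radial and reversible and $w^{\rm in}$ supported in $r\le r_0$. Let $\mathcal K$ be the set of triples $(w,w^{\rm in},e)$ with
$$\|w\|_{H^{3M}_\theta H^1_\nu}+\|w\|_{H^M(\mathbb T\times\{r<r_0/4\})}\le\varepsilon^K,\qquad\|w^{\rm in}\|_{\mathfrak B}\le\varepsilon^{K/2},\qquad|e|\le\varepsilon^K.$$
All norms here are in the variable $x$.

Given such a triple, put $s_-=|U(0,0)|^2$ and $s_+=|U(\pi,0)|^2$, and define
$$\sigma=2\,\frac{|U|^2-s_-}{s_+-s_-},\qquad B=\frac U{Q(0)},\qquad y=\frac{b_0x}{\sqrt\varepsilon},\qquad b_0^2=\frac{(1-\omega_0)Q(0)}{6|(\xi_1+\xi_2)(0)|}.$$
Taylor expansion at $x=0$ gives (6). Since $Q$ has a unique nondegenerate maximum, $\sigma<0$ for $|y|\ge2$.

Put $k_n^2=1-\omega_0+n\Omega_*$, and apply Proposition 4 with $\kappa_n^2=\varepsilon k_n^2/b_0^2$. Extend $g$ to a function supported in $[0,3]$ with comparable norm. Define
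$$\delta f(s)=\frac{b_0^3}{\varepsilon^{3/2}Q(0)}\,g\Big(2\frac{s-s_-}{s_+-s_-}\Big),\qquad F=\delta f(|U|^2)U.$$
Then $\int F_nS(k_n^2r^2)\,dx=D_n$. From here on $\mathcal G$ denotes the corresponding inverse of $-\Delta_x-k_n^2$.

Let $\chi$ be a radial cutoff that equals $1$ on $r\le r_0/2$ and is supported in $r<r_0$. Let $\mathcal A$ act on $(w_n,w_{-n})$ by $A(n\Omega_*)$. On $r\le r_0$ we have $f_{\mathbf t}=1$ along all the functions involved. So $e^{i\omega_0t}U(\Omega_*t)$ solves (1) with $f=f_{\mathbf t}+\delta f$, provided that
$$w^{\rm in}=\chi\mathcal GF,\qquad\mathcal Aw=\Xi+[\Delta,\chi]\mathcal GF+\sum e_n\boldsymbol\psi_n.\tag{11}$$
Here
$$\Xi=\Xi^\circ+\mathbf 1_{r\ge r_0}\big(\mathcal N_{\mathbf t}(\Phi^\circ+w)-\mathcal N_{\mathbf t}(\Phi^\circ)-\mathcal N_0'(Q)w\big).$$
Radial $H^1$ is an algebra on $r\ge r_0$, so $\|\Xi\|_{H^{3M}_\theta L^2_\nu}\lesssim\varepsilon^{K+1}$.

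**High harmonics.** For large $n$, on $r\le r_0$ we have
$$\Psi_{n\Omega_*}=\big(S(k_n^2r^2),\ c_nS(k_{-n}^2r^2)\big).$$
The second component grows exponentially in $r$, and it is bounded at $r_0$ by Lemma 2. So it is $O(e^{-c'\sqrt n})$ on $r\le r_0/4$, for some $c'>0$.

Pairing $[\Delta,\chi]\mathcal GF$ with $\Psi_{n\Omega_*}$ gives the same result as pairing $F$ with it. The solvability condition for (11) is therefore
$$D_n=-\int(\Xi_n,\Xi_{-n})\cdot\Psi_{n\Omega_*}-\int F_{-n}\Psi^-_{n\Omega_*}\qquad(n\ge K_0).\tag{12}$$
Set $D_n=0$ for $n<K_0$. The last term in (12) is linear in $D$ and is $O(e^{-c'\sqrt n}\|D\|)$, with constants independent of $K$. Fix $K_0\ge2M$ so large that this term is a contraction. Then (12) has a unique solution, and
$$\|D\|\lesssim\varepsilon^{K+1},\qquad|D_n|\lesssim n^{-1/2}\|(\Xi_n,\Xi_{-n})\|_{L^2_\nu}+e^{-c'\sqrt n}\|D\|.$$

For $n\ge K_0$ and $r\ge r_0/2$ we have $\mathcal GF_n=D_n\cos(k_nr)/4\pi r$. In that region the large negative harmonics are exponentially small, and the finitely many others are $O(\|D\|)$. Hence $[\Delta,\chi]\mathcal GF=O(\varepsilon^{K+1})$ in $H^{3M}_\theta L^2$.

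**Closing the map.** With $F$ and $\Xi$ fixed, solve (11) for a new triple. The solvability conditions for $1\le n<K_0$ determine $e$. For $n=1$ we require $(w_1,w_{-1})\perp\xi$. The resulting system is uniformly invertible, since $\Omega_*$ is close to the simple eigenvalue $\Omega$.

Lemma 2 gives $\|w\|_{H_\theta^{3M}H^1_\nu}+|e|\lesssim\varepsilon^{K+1}$. On $r<r_0/2$ the equation for $w$ has constant coefficients and a smooth right side. Interior elliptic regularity, which trades one $\theta$-derivative for two spatial derivatives, gives the local $H^M$ bound. Proposition 4 gives $\|w^{\rm in}\|_{\mathfrak B}\lesssim\varepsilon^{K+1-C(M)}$.

Choose $K$ large in terms of $M$ and $K_0$. For small $\varepsilon$, the map sends $\mathcal K$ into itself. The set $\mathcal K$ is convex, weakly compact and weakly metrizable. The map is weakly continuous, by local compact embeddings, the continuity in Proposition 4, and uniqueness at each linear step. The Schauder–Tychonoff theorem gives a fixed point.

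At the fixed point $\|\delta f\|_{C^{M/2-4}}\le\varepsilon^{K/2}$, so $f>0$ on $(0,\infty)$. Also $\|U(0)\|_\infty^2=s_-<s_+=\|U(\pi)\|_\infty^2$. Multiplying $u$ by $\sqrt{\delta_0}$ turns $f(s)=\delta_0s$ into $f(s)=s$ near zero. This proves (a). We postpone this rescaling until the end of the proof.

## 6. An open basin of attraction

We use modulation theory, as in [10, 12]. Constants are independent of $\varepsilon$ unless marked, and $o(1)$ refers to $\varepsilon\to0$.

### 6.1 Coordinates near the breather

For $p=(\omega,I)$ near $p_*=(\omega_0,\varepsilon^2)$ put
$$\Phi(p,\theta)=\Phi_{\mathbf t}(\omega,\sqrt Ie^{-i\theta})+w+w^{\rm in},\qquad\Omega_p=\Lambda_{\mathbf t}(\omega,I)+e_1/\varepsilon,$$
$$\varrho=i\big((i\Omega_p\partial_\theta+\Delta-\omega)\Phi+\mathcal N(\Phi)\big).$$
Put $\varrho_n=i\psi_ne^{-in\theta}$. We have $\varrho(p_*,\cdot)=0$, and by (4) and (10),
$$d_p\varrho(p_*)=\varepsilon^4(\ell_2\varrho_2+\ell_3\varrho_3)+O(\varepsilon^5).$$

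Let $\mathsf M_*,\mathsf J_*$ be the values of $\mathsf M,\mathsf J$ on the breather. Define $y=(y_2,y_3)$ by
$$\varepsilon^4\big(\mathsf M(\Phi)-\mathsf M_*,\ \mathsf J(\Phi)-\mathsf J_*\big)=y_2(1,2)+y_3(1,3).\tag{13}$$
We have $\Omega_p\partial_\theta\mathsf M=-\langle\Phi,\varrho\rangle$ and $\Omega_p\partial_\theta\mathsf E=-\langle\mathsf E',\varrho\rangle$. So at $p_*$, the $p$-derivatives of $\mathsf M$ and $\mathsf J$ equal their $\theta$-means up to $O(\varepsilon^4)$. Thus $d_py_n=\varepsilon^4(\ell_n+O(\varepsilon))$.

In an $\varepsilon$-dependent neighborhood of $p_*$, the pair $(y,\theta)$ is therefore a coordinate system, and
$$\varrho=y_2\varrho_2+y_3\varrho_3+O_{L^2_\nu}(\varepsilon|y|).\tag{14}$$
The same estimate holds after applying $\partial_\theta$.

### 6.2 Modulation

The functions $\varphi=\mathbf g\Phi(p,\theta)$ form a ten-dimensional manifold. In the coordinates $(\mathbf g,\omega,\zeta)$, with $v$ small, its tangent spaces in the rest frame are $O(\varepsilon)$-close to
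$$\mathcal T=\operatorname{span}_{\mathbb R}\{iQ,\ \partial_\omega Q,\ \partial_jQ,\ ix_jQ,\ \xi_1+\xi_2,\ i(\xi_1-\xi_2)\}.$$
The form $\langle i\cdot,\cdot\rangle$ is nondegenerate on $\mathcal T$. Let $P$ be the symplectic projection onto $\mathcal T$. By (5), $P\varrho_2=P\varrho_3=0$.

By the implicit function theorem, a nearby solution can be written as $u=\varphi+\mathbf g\eta$, with $\mathbf g\eta$ symplectically orthogonal to the manifold. Put
$$X=L^4+L^\infty,\qquad X'=L^{4/3}\cap L^1,\qquad\mathfrak a=|y|+\|\eta\|_X.$$
We work under the assumption
$$|p-p_*|+|v|+\|\eta\|_{L^2\cap L^4}\le\delta_\varepsilon,\tag{15}$$
where $\delta_\varepsilon$ is sufficiently small. Then $P\eta=O(\varepsilon\mathfrak a)$.

Let $Z=(\omega+|v|^2)\partial_\alpha+2v\cdot\partial_b+\Omega_p\partial_\theta$ and $\rho=\mathbf g\varrho$, so that $-i\mathsf E'(\varphi)=Z\varphi+\rho$. Write $\dot\varphi=Z\varphi+Y\varphi$, where $Y$ is a tangent vector. Let $\mathcal N_2$ be the Taylor remainder of $\mathsf E'$ at $\varphi$ after the linear term.

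For a coordinate field $T$, differentiate the orthogonality condition and use $\mathsf E''T\varphi=iT(Z\varphi+\rho)$. This gives
$$A_T:=\langle i(Y\varphi-\rho),T\varphi\rangle=\langle\mathbf g\eta,iT\rho\rangle+\langle\mathcal N_2,T\varphi\rangle+\langle i\mathbf g\eta,YT\varphi\rangle.\tag{16}$$
Together with (5) and (14), this yields $|Y|\lesssim\varepsilon\mathfrak a$. In particular $\dot\alpha-\omega_0$, $\dot b$ and $\dot\theta-\Omega$ are all $O(\varepsilon)$.

Direct differentiation gives
$$\dot{\mathsf M}(\varphi)=A_{\partial_\alpha},\qquad\tfrac d{dt}(v\mathsf M(\varphi))=-A_{\partial_b},\qquad\dot{\mathsf E}(\varphi)=-A_Z+\langle i\rho,Y\varphi\rangle.$$
By (16), $\dot v=O_\varepsilon(\mathfrak a^2)$. Now use $\mathsf E(\varphi)=\mathsf E(\Phi)+|v|^2\mathsf M(\Phi)$ and $\partial_\theta\Phi=O(\varepsilon)$. For the mass, use $\mathsf M(u)=\mathsf M(\Phi)+\mathsf M(\eta)$. We obtain
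$$\dot{\mathsf M}(\Phi)=-\langle\eta,iW\bar\eta+\varrho\rangle+O(\varepsilon\mathfrak a^2),\qquad\dot{\mathsf J}(\Phi)=-\langle\eta,i\partial_\theta\varrho\rangle+O(\varepsilon\mathfrak a^2).\tag{17}$$

With $V=i\mathcal N_0'(Q)-P$, the remainder satisfies
$$(\partial_t-i\Delta)(\mathbf g\eta)=\mathbf g\Big(V\eta+\sum y_n\varrho_n+h\Big),\qquad\|h\|_{X'}\lesssim\varepsilon\mathfrak a.\tag{18}$$
Indeed, the errors coming from $\mathcal N$ are bounded pointwise by a multiple of $e^{-\nu r}(\varepsilon|\eta|+|\eta|^2)+|\eta|^3$, and $\||\eta|^3\|_{X'}\lesssim\|\eta\|^2_{L^2\cap L^4}\|\eta\|_X$.

### 6.3 Linear response

Let $\mathcal H=\langle x\rangle^5L^2\supset X$, and put
$$\mathcal SF(t)=\int_0^te^{i(t-s)(\Delta-\omega_0)}F(s)\,ds.$$
We use the operator-valued Paley–Wiener lemma [13, Chapter 0]:

*If $\mathsf k\in L^1(\mathbb R_+;B(\mathcal H))$ and $1-\hat{\mathsf k}(\mu)$ is invertible for all $\operatorname{Re}\mu\ge0$, then $(1-\mathsf k*)^{-1}=1+\mathsf r*$ for some $\mathsf r\in L^1(\mathbb R_+;B(\mathcal H))$.*

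Here $\hat{\mathsf k}$ is the Laplace transform. The use of Wiener's lemma for dispersive estimates follows Beceanu [14].

Apply the lemma, after complexification, to $\mathsf k(t)=e^{it(\Delta-\omega_0)}V$. This kernel is norm continuous for $t>0$ and is $O(\langle t\rangle^{-3/2})$. Its Laplace transform is compact.

A null vector of $1-\hat{\mathsf k}(\mu)$ is an outgoing solution of $(\mu-\mathcal L+P)\eta=0$, where $\mathcal L$ is the linearized generator. The projection $P$ commutes with $\mathcal L$, and $\mathcal L$ has imaginary spectrum on $\mathcal T$. So applying $P$ gives $P\eta=0$. Admissibility then places $\eta$ in the complexification of $\mathcal T$, so $\eta=0$. Hence
$$(1-\mathcal SV)^{-1}=1+\mathsf r*,\qquad\mathsf r\in L^1.\tag{19}$$

The same invertibility gives periodic responses $\eta_n(\theta)=p_ne^{-in\theta}+\bar q_ne^{in\theta}$, for $n=2,3$, satisfying
$$\eta_n(\theta)=\int_0^\infty e^{is(\Delta-\omega_0)}(V\eta_n+\varrho_n)(\theta-\Omega s)\,ds.\tag{20}$$
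Again $P\eta_n=0$. So $(p_n,q_n)$ is the outgoing solution of $A(n\Omega)(p_n,q_n)=(\psi_n,0)$.

Multiply the second equation by $\bar q_n$. This gives $\operatorname{Im}\int Wp_n\bar q_n=0$, so $\langle\eta_n,iW\bar\eta_n\rangle$ has mean zero in $\theta$. Multiply the first equation by $\bar p_n$. This shows that the mean of $\langle\eta_n,\varrho_n\rangle$ is
$$\mathfrak F_n=\operatorname{Im}\int\psi_np_n=4\pi\sqrt{n\Omega-\omega_0}\,\lim_{r\to\infty}|rp_n|^2.$$
By Lemma 2 and the choice of $\psi_n$, we have $\mathfrak F_n>0$.

Substitute $\eta=\sum y_n\eta_n$ and $\varrho=\sum y_n\varrho_n$ in the main terms of (17). Their $\theta$-mean is $-\sum\mathfrak F_ny_n^2\,(1,n)$. By (13), they therefore contribute $\varepsilon^4\mathcal Q_n(y,\theta)$ to $\dot y_n$. Here $\mathcal Q_n$ is quadratic in $y$ and is a trigonometric polynomial in $\theta$, with mean
$$\overline{\mathcal Q}_n=-\mathfrak F_ny_n^2.\tag{21}$$

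### 6.4 Trapping

Take $T_0$ very large depending on $\varepsilon$. Put
$$a(t)=\varepsilon^{-4}(t+T_0)^{-1},\qquad z_n=\mathfrak F_ny_n/a.$$
Let $\mathcal O$ be the set of data near the breather for which
$$|z_n(0)-1|<\tfrac1{10}\quad(n=2,3),\qquad|v(0)|<1/T_0,\qquad\|\eta(0)\|_{H^1\cap L^1}<\varepsilon a(0).$$
This set is open in $H^1\cap L^1$. It is nonempty, since we may take $\eta(0)=0$.

Consider a time interval on which (15) holds and $z_n\in[\frac12,2]$. Then $|p-p_*|=O_\varepsilon(1/T_0)$. Mass conservation gives $\|\eta\|_2^2=O_\varepsilon(1/T_0)$. The $H^1$ norm is bounded, so interpolation makes $\|\eta\|_4$ small, and momentum conservation makes $v$ small. Thus (15) is strictly improved.

Apply Duhamel's formula to (18) and put $\tilde\eta=\eta/a$. The kernel is
$$\frac{t+T_0}{s+T_0}\;\mathbf g(t)^{-1}e^{i(t-s)\Delta}\mathbf g(s).$$
The propagator maps $X'$ to $X$ with norm $\lesssim\min(|t-s|^{-3/4},|t-s|^{-3/2})$. Replacing the prefactor by $1$ costs at most
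$$\int_0^t(t-s)^{-1/2}(s+T_0)^{-1}ds\lesssim T_0^{-1/2}.$$

Since $v$, $\dot b$ and $\dot\alpha-\omega_0$ are $O(\varepsilon)$, the explicit kernel shows that $\mathbf g(t)^{-1}e^{i(t-s)\Delta}\mathbf g(s)$ is $o(1)$-close to $e^{i(t-s)(\Delta-\omega_0)}$ as a map $\langle x\rangle^{-5}L^2\to\mathcal H$. This holds uniformly for $t-s$ in compact subsets of $(0,\infty)$. Both maps are $O(\langle t-s\rangle^{-3/2})$. The initial data contribute $O(\varepsilon)$ in $X$.

With $\mathfrak m=\sup\|\tilde\eta\|_X$, we therefore have
$$\mathfrak m\lesssim1+\sup\|\tilde\eta\|_{\mathcal H}+\varepsilon\mathfrak m,\qquad\Big\|\tilde\eta-\mathcal S\Big(V\tilde\eta+\sum\frac{y_n}a\varrho_n\Big)\Big\|_{\mathcal H}\le o(1)(1+\mathfrak m).$$
By (19), $\mathfrak m\lesssim1$. Hence $\mathfrak a\lesssim a$, and (17) gives $|\dot z_n|\lesssim1/T_0$.

The coefficients $y_n/a$ thus vary slowly, and $\dot\theta=\Omega+O(\varepsilon)$. By (20), $\sum(y_n/a)\eta_n(\theta(t))$ solves the same Volterra equation up to an error $o(1)+O(\langle t\rangle^{-1/2})$. Applying (19) again gives
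$$\Big\|\eta-\sum y_n\eta_n(\theta)\Big\|_{\mathcal H}\le\big(o(1)+\beta(t)\big)a(t).$$
Here $\beta$ is bounded, tends to zero as $t\to\infty$, and is independent of $\varepsilon$ and $T_0$. Consequently
$$\dot y_n=\varepsilon^4\Big(\mathcal Q_n(y,\theta)+\big(o(1)+O(\beta)\big)a^2\Big).$$

Remove the oscillation by setting
$$\hat z_n=\frac{\mathfrak F_n}a\Big(y_n-\frac{\varepsilon^4}\Omega\,\partial_\theta^{-1}(\mathcal Q_n-\overline{\mathcal Q}_n)\Big)=z_n+O(1/T_0).$$
By (21),
$$(t+T_0)\frac{d\hat z_n}{dt}=\hat z_n-\hat z_n^2+o(1)+O(\beta(t)).$$
Fix $\varepsilon$ small and $t_0$ large, so that the error is below $1/10$ for $t\ge t_0$. On $[0,t_0]$, $\hat z_n$ changes by only $O(t_0/T_0)$. After $t_0$ the interval $[\frac34,\frac54]$ is invariant. This improves the remaining bootstrap assumption, so all the estimates hold for every $t\ge0$.

### 6.5 Conclusion

We have shown that $|p-p_*|+\|\eta\|_X=O_\varepsilon(1/t)$. Hence $\dot\theta\to\Omega_*$, and $\dot v$ is integrable.

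The right side of (18) is $O_\varepsilon(\langle t\rangle^{-1})$ in $X'\subset L^{6/5}$, so it lies in $L^2_tL^{6/5}_x$. By the endpoint Strichartz estimate [15], $e^{-it\Delta}\mathbf g\eta$ converges in $L^2$. The limit lies in $H^1$ because the family is bounded there. This proves (b).

For (c), suppose such a decomposition exists. Translate by $b(t_n)$ and pass to a weak limit along a subsequence. Translates of free waves tend weakly to zero. By (b), the limit is a boost of some $e^{i\alpha}U(\theta)$, and in particular it is nonzero. By the assumed decomposition, it is the profile of a single solitary wave.

The solution with this initial value then has constant $L^\infty$ norm. By uniqueness and Galilean invariance it is also a boosted breather, whose $L^\infty$ norm is not constant. This contradiction proves (c). ∎
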